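\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\one}{\boldsymbol 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\In}{in}
\DeclareMathOperator{\Out}{out}
\DeclareMathOperator{\arr}{arr}

\begin{document}
\title[The Critical State of Activated Random Walks]{The Critical State of Activated Random Walks in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Activated Random Walks on $\Z^d$, $d\ge 11$, have a unique critical state, for every sleep rate. It is the local limit of the final configuration along any sequence of fixating systems of initially active particles that visit each vertex with probability tending to one. Its avalanches are finite, and reach a vertex at distance $r$ with probability of order $r^{2-d}$.

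In particular, the driven-dissipative stationary distribution has an infinite volume limit, the aggregate of a point source has a microscopic limit, and the two are equal. This settles, in these dimensions, conjectures of Levine and Silvestri \cite{LS}.
\end{abstract}
\maketitle

\section{Introduction}

Fix $\lambda\in(0,\infty)$ and $D\subset\Z^d$. In the \emph{activated random walk} (ARW) model on $D$, every particle is either \emph{active} or \emph{inactive}. An active particle jumps at rate 1 to a uniformly chosen neighbor, and is lost if it leaves $D$. When it has a vertex to itself it turns inactive at rate $\lambda$, and it remains so until another particle arrives. A vertex of $D$ is \emph{visited} if it ever holds an active particle. The system \emph{fixates} if every vertex is eventually free of active particles, and it then leaves a \emph{final configuration} $\sigma\in\{0,1\}^D$ of inactive ones. We write $\Fix_D(\eta)$ for the final configuration obtained from $\eta_z$ active particles at each $z\in D$. Adding an active particle to a final configuration starts an \emph{avalanche}.

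There are several ways to bring this model to criticality. One may tune the density: if $\eta$ is i.i.d.\ with mean $\rho$, the system on $\Z^d$ a.s.\ fixates for $\rho<\rho_c$ and a.s.\ does not for $\rho>\rho_c$, where $\rho_c$ depends only on $d$ and $\lambda$ \cite{RSZ}. One may run avalanche after avalanche on a finite set $V$. The only law preserved by all of them is the law $\pi_V$ of $\Fix_V(\one)$ \cite{LL}. Or one may release many particles from a single vertex. The interest in ARW comes from the prediction that these procedures lead to one and the same state, whose avalanches obey power laws \cite{DRS,Rolla,LS}.

We use the following standard construction. Each vertex $z$ carries a \emph{stack} of i.i.d.\ instructions $I_z(1),I_z(2),\dots$. An instruction is a \emph{sleep} with probability $\lambda/(1+\lambda)$, and otherwise a \emph{jump} to a uniform neighbor. To \emph{topple} $z$ is to use its next instruction. This is legal if $z$ holds an active particle, and a sleep has no effect unless that particle is alone. Given $\sigma\in\{0,1\}^D$, let $s_z(0)=\sigma_z$, and for $k\ge1$ let $s_z(k)$ be the indicator that $I_z(k)$ is a sleep. For $u\in\N^D$, let $\In_z(u)$ and $\Out_z(u)$ count the jumps into and out of $z$ when each $y$ is toppled $u_y$ times, and put
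$$\Phi_z(u)=s_z(u_z)-s_z(0)+\Out_z(u)-\In_z(u).$$

\textbf{Least Action Principle}: Add $\xi_z\ge0$ active particles to $\sigma$ at each $z\in D$. The system fixates if and only if $\Phi(u)\ge\xi$ has a solution $u\in\N^D$. In that case there is a least solution, called the \emph{odometer}. It counts the topplings performed, whatever their legal order. It satisfies $\Phi(u)=\xi$, and the final configuration is $(s_z(u_z))_{z\in D}$.

\medskip
See \cite{Rolla}, and \cite{HJJ} for the formulation by inequalities. The unused instructions are again i.i.d., independently of those used.

Call a probability measure on $\{0,1\}^{\Z^d}$ a \emph{critical state} if, for every $x$, the avalanche from $x$ has two properties. First, the expected number of topplings at $z$ is finite and tends to 0 as $z\to\infty$. Second, the avalanche preserves the measure. Convergence of configurations will always mean convergence in distribution on every finite set.

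\begin{theorem}\label{main}
Let $d\ge11$ and $\lambda\in(0,\infty)$. There is exactly one critical state $\pi$, and it is translation invariant and mixing. Moreover, let $D_n\subset\Z^d$, and let $\eta_n$ be configurations of active particles on $D_n$ which are independent of the stacks and fixate a.s. If every vertex of $\Z^d$ is visited with probability tending to 1, then $\Fix_{D_n}(\eta_n)$ converges to $\pi$.
\end{theorem}

\begin{theorem}\label{power}
Let $d\ge11$ and $\lambda\in(0,\infty)$. Under $\pi$, the avalanche from $0$ is a.s.\ finite. The probability that it visits $z\ne0$ lies between $c|z|^{2-d}$ and $C|z|^{2-d}$, where $c,C>0$ depend only on $d$ and $\lambda$.
\end{theorem}

Theorem~\ref{main} has the following consequence. It proves, for $d\ge11$, the conjectures of \cite[Sections 2.3 and 5.2]{LS}, and shows that the two limits considered there coincide.

\begin{corollary}\label{limits}
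Let $d\ge11$. Then $\pi_{V_n}\to\pi$ for all finite sets $V_n\uparrow\Z^d$, and $\Fix_{\Z^d}(n\delta_0)\to\pi$. If $\eta$ is i.i.d.\ and does not fixate on $\Z^d$, then also $\Fix_{V_n}(\eta)\to\pi$. The density of $\pi$ is $\rho_c$.
\end{corollary}
\begin{proof}
In the first case all of $V_n$ is visited. In the other two, the odometer tends to infinity at some vertex, hence at its neighbors, hence everywhere. So Theorem~\ref{main} applies.

Let $\rho_\pi$ be the density of $\pi$, let $V$ be a large box, and let $\eta$ be i.i.d.\ with mean $\rho$. Applying the theorem to translates of $V$ shows that the mean density of $\pi_V$ tends to $\rho_\pi$, and so does that of $\Fix_V(\eta)$ if $\rho>\rho_c$. Particles are not created, so $\rho_\pi\le\rho_c$. If $\rho<\rho_c$, the expected number of particles lost from $V$ is $o(|V|)$, by \cite[Proposition 3]{RT}, which rests on the fixation theorem of Amir and Gurel-Gurevich \cite{AGG}. By Claim~\ref{extra}(a) below, an extra particle causes at most one extra loss on average. Since $\Fix_V(\eta+\one)$ has law $\pi_V$, we get $\rho_\pi\ge\rho$.
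\end{proof}

As far as we know, none of these limits was known to exist in any dimension. The closest results concern $d=1$. There Hoffman, Johnson and Junge \cite{HJJ} proved that the various densities agree (see also Forien \cite{Forien}), Hoffman, Richey and Son \cite{HRS} found the limiting one-vertex marginal for a point source, and \cite{HJJM2,JJM} give lower bounds on the tail of an avalanche. For the abelian sandpile, the infinite volume limit, the finiteness of avalanches and the exponent $d-2$ are in \cite{AJ,JR,JRS}. Those proofs use a bijection with spanning trees, which is not available here.

Our substitute is to split an avalanche into \emph{waves}, as in \cite{IKP} and in the weak stabilization of \cite{ST}, and then to split each wave again. This attaches a loop-erased random walk to every toppling, and the system off that walk turns out to be exactly stationary. No smallness of $\lambda$, $1/\lambda$ or $1/d$ is needed, only the convergence of certain sums.

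We leave open the dimensions $d\le10$. We also do not identify the limit of $\Fix_{\Z^d}(\eta)$, for Poisson $\eta$, as $\rho\uparrow\rho_c$. Theorem~\ref{main} shows that it is $\pi$ provided that there is no fixation at $\rho_c$.

\section{Proof of Theorem~\ref{main}}

We will show that every limit in question carries a stationary record of its past and future avalanches, and that deleting a distant vertex from such a system has very little effect near the origin. Deleting enough vertices leaves a finite set, where the stationary law is unique.

Throughout, $d\ge11$, and $c,C$ are positive constants depending only on $d,\lambda$. We write $|x|$ for the graph norm, $\br{x}=\max(1,|x|)$, and $B(x,R)$ for a ball. Let $P$ be the transition operator of simple random walk, $G_D$ its Green function with killing outside $D$, and $G=G_{\Z^d}$. Thus $G(x,y)$ is of order $\br{x-y}^{2-d}$. The random walk facts that we use are in \cite{LawL}. Functions are tacitly restricted to the set under consideration.

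The first claim uses the forced walks of \cite{Shellef,LL,Forien}. Its second part is a form of the preemptive abelian property of \cite{HJJM}.

\begin{claim}\label{extra}
Let $\eta$ be a configuration of active particles on $D$ which is independent of the stacks and fixates a.s., and let $x\in D$.
\begin{enumerate}[(a)]
\item An extra particle at $x$ increases the odometer at $z$ by at most $(1+\lambda)G_D(x,z)$ in expectation.
\item If $x'$ is a uniform neighbor of $x$, the total variation distance between $\Fix_D(\eta+\delta_x)$ and $\Fix_D(\eta+\delta_{x'})$ is at most the probability that $\eta$ does not visit $x$.
\end{enumerate}
\end{claim}
\begin{proof}
Let $u\le u^+$ be the odometers of $\eta$ and $\eta+\delta_x$. Move the extra particle by itself according to the stacks, ignoring sleeps. It performs a simple random walk, and uses $u'_z$ instructions at $z$, where $\E u'_z=(1+\lambda)G_D(x,z)$. The odometer $u''$ of $\eta$ for the remaining instructions has the law of $u$, and $u^+\le u'+u''$ by least action. Hence $\E(\min(u^+_z,N)-\min(u_z,N))\le\E u'_z$. Letting $N\to\infty$ gives (a).

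For (b), let $x'$ be the target of the first jump at $x$, and obtain stacks $I'$ by discarding the instructions at $x$ up to and including that jump. They are i.i.d.\ and independent of $x'$. If $\eta$ visits $x$, finitely many legal topplings at other vertices bring one of its particles there. Perform them for $\eta+\delta_x$, and then topple $x$, legally, until its first jump. Perform the same topplings off $x$ for $\eta+\delta_{x'}$ with the stacks $I'$. The two systems now have the same particle numbers, current values of $s$, and unused instructions. So they have the same final configuration.
\end{proof}

In passing to a limit we must allow, at first, for avalanches that go to infinity and come back. We therefore keep the odometers as part of the data. Let the stacks be indexed by $k\in\Z$, let $s_z(k)$ indicate a sleep for all $k$, and put $\sigma_z=s_z(0)$. For $U\subset D$ and a \emph{position} $u\in\Z^U$, define $\In$, $\Out$ and $\Phi$ as before, counting only jumps made from $U$. If $u_y<0$, the instructions $I_y(u_y+1),\dots,I_y(0)$ are counted with a minus sign, and we say that they are \emph{undone}.

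A \emph{history} $\omega$ on $D$ consists of such stacks and, for each $U\subset D$ with $D\setminus U$ finite, a nondecreasing map $\xi\mapsto u^U(\xi)\in\Z^U$, defined for finitely supported $\xi\in\Z^U$. We require $u^U(0)=0$, $\Phi(u^U(\xi))=\xi$, and the following \emph{consistency} condition for every finite $S\subset U$:
\begin{equation}\label{cons}
\begin{gathered}
u^U(\xi)\text{ is the least solution of }\Phi(u)\ge\xi\text{ of the form}\\
u=\big(t,\ u^{U\setminus S}(\xi+\In(t))\big),\qquad t\in\Z^S .
\end{gathered}
\end{equation}
Moving the origin of the stacks to $u=u^U(\xi)$ gives a history $\omega^U_\xi$ on $U$, whose maps are $\zeta\mapsto u^{U'}(\zeta+\Phi(u|_{U'}))-u|_{U'}$. A random history is \emph{steady} if
\begin{enumerate}[(S1)]
\item $\omega^D_\xi$ has the law of $\omega$ for every $\xi$;
\item for finite $S$, the instructions $I_z(k)$ with $z\in S$, $k\ge1$ are i.i.d.\ with the usual law, and independent of the other instructions on $S$ together with $\omega_0^{D\setminus S}$;
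\item for every $x$, $\E u^D_z(\delta_x)$ is finite and tends to 0 as $z\to\infty$.
\end{enumerate}

\begin{claim}\label{lift}
Every critical state, and every subsequential limit of $\Fix_{D_n}(\eta_n)$ as in Theorem~\ref{main}, is the law of $\sigma$ in a steady history on $\Z^d$.
\end{claim}
\begin{proof}
Let $f:\{0,1\}^W\to[0,1]$ with $W$ finite. Applying Claim~\ref{extra}(b) $m$ times, and then (a), gives
$$\limsup_n\big|\E f(\Fix_{D_n}(\eta_n+\delta_x))-\E f(\Fix_{D_n}(\eta_n))\big|\le C\sum_{w\in W}P^mG(x,w).$$
The right side tends to 0 with $m$. Extra particles only enlarge the visited set, so we may repeat this, and any fixed finite addition leaves the limit unchanged. The same is then true of adding $\Xi_n$, whose coordinates on $B(0,K_n)$ are independent and uniform in $\{1,\dots,K_n\}$, if $K_n\to\infty$ slowly enough.

For $\xi\ge0$, let $u^U(\xi)$ be the odometer on $U\cap D_n$ when $\xi$ is added to $\Fix_{D_n}(\eta_n)$. By least action these maps meet the requirements on a history, for $\xi,t\ge0$. Move the origin to $u^{\Z^d}(\Xi_n)$. Any given instruction, and any given $u^U(\xi)$, is now defined with probability tending to 1. For fixed $\xi$, the total variation distance between $\Xi_n$ and $\Xi_n+\xi$ tends to 0. Together with Claim~\ref{extra}(a) and
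$$u^{\Z^d}(-\xi^-)\le u^U(\xi)\le u^{\Z^d}(\xi^+),$$
this shows that these countably many discrete variables are tight. Each instance of our requirements involves finitely many of them, so any subsequential limit is a history. It inherits (S2), it satisfies (S1) by the choice of $\Xi_n$, and it satisfies (S3) by Claim~\ref{extra}(a) and Fatou's lemma. For a critical state, use a sample of that state in place of $\Fix_{D_n}(\eta_n)$.
\end{proof}

Steady histories obey the analogue of Dhar's formula \cite{Dhar}:
\begin{equation}\label{mean}
\E u^D(\xi)=(1+\lambda)G_D\xi,\qquad \tfrac1n u^D(n\delta_y)\to(1+\lambda)G_D(y,\cdot)\quad\text{a.s.}
\end{equation}
Indeed, by the ergodic theorem $u^D(n\delta_y)/n$ has a limit $(1+\lambda)g$, with mean $\E u^D(\delta_y)$. The equation $\Phi=n\delta_y$ and the law of large numbers for the stacks give $g=\delta_y+Pg$ on $D$, where $g=0$ off $D$. Thus $g\ge G_D(y,\cdot)$. By (S3) and the maximum principle $\E g=G_D(y,\cdot)$. Finally, $\E u^D(\xi)$ is additive in $\xi$ by (S1).

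Now fix $x\in D$, and let $D'=D\setminus\{x\}$. Run the avalanche from $x$ by toppling $x$ once, letting $D'$ fixate, and repeating. By \eqref{cons} this ends after $\tau=u^D_x(\delta_x)\ge1$ rounds. After $k$ rounds we see the history $\omega^{[k]}=\omega^{D'}_{\In(k\delta_x)}$ on $D'$ and the stack $J^{[k]}=I_x(k+\cdot)$ at $x$. The next claim is a form of Kac's tower construction.

\begin{claim}\label{cut}
If $\omega$ is steady, there is a steady history $\omega'$ on $D'$ such that for all $F\ge0$,
$$\E\sum_{k=0}^{\tau-1}F(\omega^{[k]},J^{[k]})=(1+\lambda)G_D(x,x)\,\E F(\omega',J),$$
where $(J(k))_{k\in\Z}$ is an i.i.d.\ stack independent of $\omega'$.
\end{claim}
\begin{proof}
By \eqref{mean} the formula defines a probability law for $(\omega',J)$. Let $F$ be bounded and $\xi$ be supported on $D'$. By (S1), $n$ times the left side equals
$$\E\sum_{u^D_x(\xi)\le k<u^D_x(\xi+n\delta_x)}F\big(\omega^{D'}_{\xi+\In(k\delta_x)},J^{[k]}\big).$$
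Replacing the limits of summation by $0$ and $u_x^D(n\delta_x)$, or shifting them by 1, changes this by an amount bounded in $n$. So the law of $(\omega',J)$ is invariant under moving $\omega'$ by $\xi$, and also under the passage from $k$ to $k+1$. The first invariance holds conditionally on $J$, so $\xi$ may depend on $J$. The second shifts $J$ and moves $\omega'$ by an amount determined by $J(1)$. Combining them, we find that the law is invariant under shifting $J$ alone.

Let $S\subset D'$ be finite. By \eqref{cons}, the event that $k<\tau$ and that the position on $S$ after $k$ rounds is $t$ depends only on $\omega_0^{D'\setminus S}$ and on the instructions at $S$ and $x$ with indices at most $t$ and $k$. The later instructions are therefore i.i.d.\ and independent of these data. This gives (S2) for $\omega'$. With $S=\emptyset$, it shows that $(J(k))_{k\ge1}$ is i.i.d.\ and independent of $\omega'$. By shift invariance, so is all of $J$.

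For $k<\tau$ we have $u^{D'}(\In(k\delta_x)+n\delta_y)\le u^D(\delta_x+n\delta_y)$. Divide by $n$ and use \eqref{mean}. The ergodic theorem for $\omega'$ then bounds its mean odometer by $(1+\lambda)G(y,\cdot)$, giving (S3).
\end{proof}

We say that $\omega'$ is obtained by \emph{deleting} $x$. This operation can be iterated. Call the avalanche from $x_0=x$ a \emph{wave} of depth 0. A wave of depth $n$ has a self-avoiding \emph{spine} $\gamma=(x_0,\dots,x_n)$. It is the avalanche from $x_n$ in a history $\omega_n$ on $D_n=D\setminus\{x_0,\dots,x_{n-1}\}$, run in rounds as above. Its topplings at $x_n$ are called \emph{steps}. A step which sends a particle to a vertex $x_{n+1}\in D_{n+1}$ starts a \emph{child} wave, with spine $(x_0,\dots,x_{n+1})$. Particles that land on the spine wait there for their turn.

Just before a step with spine $\gamma$ we see a history $\omega_{n+1}$ on $D\setminus\gamma$. Let $J_i$ be the stack at $x_i$, indexed so that $J_i(1)$ is the jump that started the current wave of depth $i+1$, or, for $i=n$, the instruction about to be used. Claim~\ref{cut} gives, by induction,
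\begin{equation}\label{spine}
\E\sum_{\text{steps with spine }\gamma}F(\omega_{n+1},J_0,\dots,J_n)=(1+\lambda)\mu(\gamma)\,\E_\gamma F,
\end{equation}
where
$$\mu(\gamma)=(2d)^{-n}\prod_{i=0}^nG_{D_i}(x_i,x_i).$$
Under $\P_\gamma$ the arguments of $F$ are independent, $\omega_{n+1}$ is steady, and the stacks are i.i.d., except that $J_i(1)$ is the jump to $x_{i+1}$ for $i<n$. The same formula holds for the sum over \emph{waves} with spine $\gamma$ of a function of $(\omega_n,J_0,\dots,J_{n-1})$, with the factor $(1+\lambda)\mu(\gamma)$ replaced by $\mu(\gamma)/G_{D_n}(x_n,x_n)\le\mu(\gamma)$.

Give a nearest neighbor path of length $k$ the weight $(2d)^{-k}$. Splitting it at its last visits to $x_0,x_1,\dots$ shows that $\mu(\gamma)$ is the total weight of the paths in $D$ whose loop erasure is $\gamma$. In particular $\sum_{\gamma:x\to z}\mu(\gamma)=G_D(x,z)$.

\begin{claim}\label{finite}
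In a steady history, every avalanche a.s.\ consists of finitely many topplings.
\end{claim}
\begin{proof}
Let $b_n$ be the expected number of waves of depth $n$, and $a_n$ the expected number of infinite ones. An infinite wave has an infinite child, so $a_n$ is nondecreasing.

We first show that $\liminf b_n\le C$. Let $X$ be a simple random walk and $\ell_t$ the length of the loop erasure of $X[0,t]$, so that $b_n\le\sum_t\P(\ell_t=n)$. Put $m=\lceil\sqrt t\,\rceil$. The probability that $X[0,t]$ makes a loop of duration at least $m$ is at most $Ctm^{1-d/2}\le Ct^{-5/4}$. If it makes none, then $\ell_t$ is at least the number of $i\in[m,t-m]$ with $X[i-m,i]\cap X[i+1,i+m]=\emptyset$. These events have probability at least $c$, as $d\ge5$, and are independent along each residue class modulo $2m$. By Hoeffding's inequality $\sum_t\P(\ell_t<ct)<\infty$ for some $c>0$. Hence $\sum_{n\le N}b_n\le CN$.

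Fix $k$, and consider a wave of depth $n\ge k$. Suppose that, for $n-k\le i<n$, the instruction $J_i(0)$ is a sleep and $J_i(2),\dots,J_i(k+1)$ are jumps to $x_{i+1}$. In the wave version of \eqref{spine} this has some probability $c_k>0$, independently of $\omega_n$. Each of these $x_i$ was toppled after a sleep, so it still holds a particle after $J_i(1)$. Let $e_i$ be the number of further jumps that it makes before the ancestor of depth $n-k$ ends. If $e_i<k$ it ends empty, so $e_i\ge1+\min(e_{i-1},k)$, where $e_{n-k-1}=0$. It follows that $e_{n-1}\ge k$.

Thus the ancestor contains our wave and the next $k$ avalanches from $x_n$ in $\omega_n$. If our wave and one of these are infinite, then infinitely many topplings of the ancestor remain after our wave. In that case it is not the last infinite descendant of depth $n$.

In a stationary sequence of avalanches, the probability that the first is infinite and the next $k$ are finite is at most $1/(k+1)$, since $k+1$ shifts of this event are disjoint. Counting infinite descendants that are not last, we get
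$$a_n-a_{n-k}\ge c_k\Big(a_n-\frac{b_n}{k+1}\Big).$$
As $a_n\le b_n$, the sequence $a_n$ is bounded, and the left side tends to 0. So $\lim a_n\le C/(k+1)$ for every $k$, and $a_0=0$.
\end{proof}

It follows that for $\xi\ge0$, $u^D(\xi)$ is the true odometer. Indeed, it dominates that odometer by least action, and is dominated by it by \eqref{cons}, with $S$ the support of $u^D(\xi)$. So the law of $\sigma$ is preserved by avalanches, and it is a critical state if $D=\Z^d$. Also, every toppling of an avalanche is a step of exactly one wave.

Here is the main estimate, which we prove in the next section. An avalanche from $x$ reaches $w$ with probability at most $CG(x,w)$. The claim is that the influence of $x$ on $w$ is of smaller order than this.

\begin{claim}\label{influence}
There is a function $\eps(r)\to0$, depending only on $d$ and $\lambda$, with the following property. Let $\sigma$ be the configuration of a steady history on $D$, and $\sigma'$ that of the history obtained by deleting $x$. For finite $W\subset D\setminus\{x\}$ and $f:\{0,1\}^W\to[0,1]$,
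$$|\E f(\sigma')-\E f(\sigma)|\le\sum_{w\in W}\eps(|x-w|)\sqrt{G_D(x,w)G(x,w)}.$$
\end{claim}

Fix such $W$ and $f$, and a large integer $R$. Let $T$ contain each vertex with $R\le|x|<R^2$ independently with probability $R^{-2}$, and all the vertices with $|x|=R^2$. Starting from a steady history on $\Z^d$, delete the vertices of $T$ in order of increasing norm. Let $D(x)$ be the domain just before $x$ is deleted, and let $T_i=\{x\in T:iR\le|x|<(i+1)R\}$ for $1\le i\le R$.

For every $y$ we have $\E\sum_{x\in T_i}G(y,x)\le Ci^4$. A walk crossing an annulus of width $R$ visits $cR^2$ distinct vertices in it with conditional probability at least $c$. So, averaged over $T$, a walk from $w\in W$ reaches norm $iR$ before $T_1\cup\dots\cup T_{i-1}$ with probability at most $Ce^{-ci}$. These sets are independent of $T_i$, and the strong Markov property gives
$$\E\sum_{x\in T_i}G_{D(x)}(w,x)\le Ci^4e^{-ci}.$$
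By Cauchy--Schwarz we can fix $T$, regardless of the history, so that
$$\sum_{w\in W}\sum_{x\in T}\sqrt{G_{D(x)}(x,w)G(x,w)}\le C|W|.$$
After all the deletions the finite set $V=B(0,R^2)\setminus T$ is cut off from the other vertices. The configuration on it is preserved by avalanches, so it has law $\pi_V$. Claim~\ref{influence} yields
$$|\E f(\sigma)-\pi_V(f)|\le C|W|\sup_{r\ge R/2}\eps(r).$$
Letting $R\to\infty$, we see that $\sigma$ has the same law $\pi$ in all steady histories on $\Z^d$. By Claim~\ref{lift} and compactness, a critical state exists, it equals $\pi$, and $\Fix_{D_n}(\eta_n)\to\pi$. Uniqueness implies translation invariance.

Finally, let $A$ be a cylinder event with $\pi(A)>0$. Let $h$ be a weak limit in $L^2(\pi)$ of the indicators of translates of $A$ going to infinity. An avalanche is finite, so it alters these indicators with probability tending to 0. Hence $h\pi/\pi(A)$ is preserved by avalanches, and as $h\le1$ it is a critical state. Therefore $h=\pi(A)$, which is mixing. \qed

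\section{Proof of Claim~\ref{influence}}

We will express the effect of deleting $x$ through the numbers of particles waiting on a spine from $x$ to $w$. We then need to show that the numbers near $x$ hardly depend on the stack at $w$.

Fix a spine $\gamma=(x_0,\dots,x_n)$ from $x$ to $w$. Let $S$ be its set of vertices, $S^+$ the set of vertices within distance 1 of $S$, and $U=D\setminus S$. We work under $\P_\gamma$, with the stacks $J_i$ on $S$ and the history $\omega_{n+1}$ on $U$. For $r=(r_0,\dots,r_n)\in\N^S$ put
$$[r]=\big(-r,\ u^U(\In(-r))\big),\qquad \Psi_i(r)=\Phi_{x_i}([r]).$$
The position $[r]$ is reached by undoing $r_i$ instructions at each $x_i$, along with their consequences in $U$. Note that $\Psi_i$ is nondecreasing in $r_l$ for $l\ne i$, and is nonnegative when $r_i=0$. Call $r$ \emph{admissible} if $\Psi(r)\ge0$.

Write the number of particles at $x_i$ just before the step as $q_i+s_{x_i}(0)+\one_{i=n}$.

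\begin{claim}\label{queue}
The numbers $q_n,\dots,q_0$ are determined by the recursion
$$q_i=\max\{\Psi_i(r):\ r_l=0\text{ for }l<i,\ \ \Psi_l(r)\ge q_l\text{ for }l>i\}.$$
They are nonnegative, and so every maximizer is admissible.
\end{claim}
\begin{proof}
By \eqref{cons}, the current wave of depth $i$ started from a position on $D_i$ of the form $[r^i]$, with $r^i_l=0$ for $l<i$. Here we use that the jumps $J_l(1)$, $l<n$, do not land in $U$. Counting the particles that have entered and left $x_l$ since then gives $\Psi_l(r^i)=q_l$ for all $l\ge i$.

If some $r$ in the set had $\Psi_i(r)>q_i$, then $\Phi([r])-\Phi([r^i])\ge\delta_{x_i}$ on $D_i$. By \eqref{cons} the wave would end at a position at most $[r]$. This is impossible, since it uses $J_i(1)$. Finally $q_i\ge\Psi_i(r^{i+1})\ge0$, where $r^{n+1}=0$.
\end{proof}

Let $\tilde q_i$ be the numbers given by the recursion after $J_n(0)$ and $J_n(1)$ are exchanged. This exchange preserves $\P_\gamma$. Our aim is to bound
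$$\Delta(\gamma)=G(x,w)+\sum_{i=0}^nG(x,x_i)\,\E_\gamma|q_i-\tilde q_i|.$$

We first show that admissible vectors undo few jumps, because the spine is too thin to sustain many. For a vertex $a$ and a finite set $A$, let $\theta_a(A)$ be the least $\theta\ge1$ such that
$$|A\cap B(y,R)|\le\theta R^2(R+|y-a|)^{1/100}\qquad\text{for all }y\in\Z^d,\ R=1,2,\dots$$
For $v\in\N^D$, extended by zero, take the last $v_y$ jumps of nonpositive index in the stack at each $y$, and let $\arr_z(v)$ count those that go to $z$. Call $v$ \emph{balanced} if two conditions hold. First, $v\le\arr(v)+2$. Second, on $U$ it counts the jumps undone by $u^U(-\zeta)$, where $\zeta$ records the targets of the jumps taken at $S$. If $r$ is admissible, then the vector $v(r)$ of the numbers of jumps undone by $[r]$ is balanced. In fact $v(r)\le\arr(v(r))+1$.

\begin{claim}\label{barrier}
Let $a\in\Z^d$, $M\ge1$ and $\alpha\in\{4/3,4\}$. Outside an event of $\P_\gamma$-probability at most $C\theta_a(S)^2M^{2/\alpha-5/3}$, every balanced $v$ satisfies $v_y\le\max(M,|y-a|^\alpha)$ for all $y\in S^+$.
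\end{claim}
\begin{proof}
Write $\theta=\theta_a(S)$. We may assume that $M$ is large. If $v$ violates the bound, choose $y\in S^+$ with $v_y$ maximal subject to $v_y>|y-a|^\alpha$. Choose $H\in\{M,2M,4M,\dots\}$ with $H\le v_y<2H$. Then $|y-a|\le(2H)^{1/\alpha}$, and on $S$ we have $v\le\phi$, where $\phi(z)=\lceil\max(2H,|z-a|^\alpha)\rceil$. Let us bound the probability that such a $v$ exists for given $H$ and $y$.

Let $\bar v=\phi$ on $S$. On $U$, let $\bar v$ count the jumps undone by $u^U(-\bar\zeta)$, where $\bar\zeta_z=\sum_{z'\in S,\,z'\sim z}\phi(z')$. Then $v\le\bar v$ by monotonicity. Since $\bar\zeta$ is deterministic, \eqref{mean} gives $\E_\gamma\bar v\le C\sum_{z\in S}\phi(z)G(z,\cdot)$.

Put $\ell=\lfloor H^{0.49}\rfloor$. Consider the event that, at every vertex of $D\cap B(y,\ell+1)$ and for every $k$, at most $(1+1/\ell)k/2d+\sqrt H$ of the last $k$ jumps go in any one direction. On $S$ these jumps are i.i.d. At a vertex of $U$ their law is at most $C$ times the i.i.d.\ law, by the term $k=0$ in Claim~\ref{cut}. By Hoeffding's inequality the event fails with probability at most $C\ell^{d+2}\exp(-cH^{0.01})$. When it holds, $v\le(1+1/\ell)Pv+C\sqrt H$ on $B(y,\ell)$. Iterating $\ell$ times gives
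$$H\le v_y\le e\,(P^\ell\bar v)_y+C\ell\sqrt H,$$
so that $(P^\ell\bar v)_y\ge H/4$.

Now $P^\ell G(y,z)\le C(\sqrt\ell+|y-z|)^{2-d}$. Also $\phi(z)\le CH(1+|y-z|/\sqrt\ell)^4$, because $\ell^2\le H$. Summing over dyadic annuli around $y$, we obtain
$$\E_\gamma(P^\ell\bar v)_y\le C\theta H^{1.01}\ell^{(4-d)/2}\le C\theta H^{1-1.705}.$$
By Markov's inequality, the probability for given $H$ and $y$ is at most $C\theta H^{-1.705}$. There are at most $C\theta H^{2/\alpha+0.01}$ choices of $y$. Summing over $y$ and $H$ finishes the proof.
\end{proof}

We have $q_i\le1+\arr_{x_i}(v(r))$ for a maximizer $r$. So Claim~\ref{barrier}, with $a=x_i$ and $\alpha=4$, gives
\begin{equation}\label{tail}
\P_\gamma(q_i>M)\le C\theta_{x_i}(S)^2M^{-7/6}.
\end{equation}
Consequently $\E_\gamma|q_i-\tilde q_i|\le C\theta_{x_i}(S)^2\,\P_\gamma(q_i\ne\tilde q_i)^{1/7}$. Since $\theta_{x_i}(S)\le\theta_x(S)(1+|x_i-x|)^{1/100}$, we get
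\begin{equation}\label{delta}
\Delta(\gamma)\le G(x,w)+C\theta_x(S)^2\sum_i\br{x_i-x}^{3-d}\,\P_\gamma(q_i\ne\tilde q_i)^{1/7}\le C\theta_x(S)^3.
\end{equation}

Next we show that distant avalanches rarely meet.

\begin{claim}\label{bubble}
In a steady history on $U$, for deterministic $\xi,\xi'\ge0$, the supports of $u^U(\xi)$ and $u^U(\xi')$ intersect with probability at most $C\sum_{y,y'}\xi_y\xi'_{y'}\br{y-y'}^{4-d}$.
\end{claim}
\begin{proof}
Let $A$ be the support of $u^U(\xi')$. Add the particles of $\xi$ one at a time, and run each avalanche wave by wave. If the supports intersect, stop at the start of the first wave whose spine ends at a vertex $z\in A$. No vertex of $A$ has been toppled so far. Hence $A$ lies in the domain of this wave, with its original configuration and stacks, and adding $\xi'$ in the history of this wave would topple $z$. By the wave version of \eqref{spine} and by \eqref{mean}, the expected number of waves with this last property is at most
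$$C\sum_{y,z,y'}\xi_y\,G(y,z)\,G(y',z)\,\xi'_{y'}.$$
Summing over $z$ gives the claim.
\end{proof}

We also need to know what a typical spine looks like. Let $\Q$ be the probability measure on paths $\beta$ from $x$ to $w$ in $\Z^d$ which gives mass $(2d)^{-k}/G(x,w)$ to each path of length $k$. Given $\theta,\delta,j$, call a time $t$ \emph{good} if, with $a=\beta_t$, we have $\theta_a(\beta)\le\theta$ and
$$\Sigma_t:=\sum_{k\le t}\ \sum_{k'\ge t+j}\br{\beta_k-a}^{4/3}\br{\beta_{k'}-a}^{4/3}\br{\beta_k-\beta_{k'}}^{4-d}\le\delta.$$

\begin{claim}\label{good}
We have $\Q(\theta_x(\beta)>\theta)\le Ce^{-c\theta}$. For every $\eps>0$ there is $\theta$, and then for every $\delta>0$ there is $j$, such that each fixed $t\ge0$ is good with probability at least $1-\eps$ once $|x-w|$ is large enough.
\end{claim}
\begin{proof}
Under $\Q$ the path is a Markov chain. Started at $z$, its expected number of visits to $y$ is
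\begin{equation}\label{3G}
G(z,y)G(y,w)/G(z,w)\le C\big(G(z,y)+G(y,w)\big).
\end{equation}
So from any starting point it spends expected time at most $CR^2$ in a ball of radius $R$. By the Markov property, this time exceeds $kR^2$ with probability at most $Ce^{-ck}$. A union bound over $y$ and $R$ proves the first assertion. The same argument applies to simple random walk.

If $|x-w|\ge2t$, the law of $\beta[0,t]$ is at most $C$ times that of a simple random walk. Apply the above to its reversal, and to the path after time $t$. This gives $\Q(\theta_a(\beta)>\theta)\le Ce^{-c\theta}$.

For fixed $t$, the terms of $\Sigma_t$ with $|\beta_{k'}-a|>|a-w|/2$ have total expectation $O(|x-w|^{22/3-d})$, by \eqref{3G}. The other terms have total expectation at most
$$C\sum_{y,y'}G(0,y)\,P^jG(0,y')\,\br{y}^{4/3}\br{y'}^{4/3}\br{y-y'}^{4-d}\le C\sum_{y'}P^jG(0,y')\br{y'}^{26/3-d}.$$
The last sum is finite for $j=0$, because $d>32/3$. It therefore tends to 0 as $j\to\infty$, and Markov's inequality completes the proof.
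\end{proof}

Let $\Delta^*(\beta)$ be the supremum of $\Delta(\gamma)$, where $\gamma$ is the loop erasure of $\beta$, over all sets $D$ containing $\beta$ and all steady histories on them.

\begin{claim}\label{forget}
The second moment of $\Delta^*$ under $\Q$ is bounded, and tends to 0 as $|x-w|\to\infty$.
\end{claim}
\begin{proof}
Boundedness follows from \eqref{delta} and Claim~\ref{good}. For $m<n$, let $r^{\le m}$ be $r$ with its coordinates beyond $m$ set to zero. Call $m$ a \emph{break} if $\Psi_l(r)=\Psi_l(r^{\le m})$ for all $l\le m$ and all admissible $r$.

Suppose that $m$ is a break both before and after the exchange. We show by downward induction that $q_i=\tilde q_i$ for $i\le m$. Let $r$ be a maximizer for $q_i$, and let $\tilde r$ be a maximizer for $\tilde q_{m+1}$. The values $\Psi_l(r^{\le m})$ with $l\le m$ do not involve $J_n$. By monotonicity and the induction hypothesis, $r^{\le m}+\tilde r$ satisfies the constraints defining $\tilde q_i$, and gives a value at least $q_i$. So $\tilde q_i\ge q_i$, and equality follows by symmetry.

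To produce breaks, fix a small $\eps>0$ and choose constants in the following order. Take $\theta$ from Claim~\ref{good}. Take $M$ with $\theta^2M^{-1/6}\le\eps$, then $\delta=\eps/M^2$, and then $j$ from Claim~\ref{good}. Put
$$M'=\lceil\max(M,(2j)^{4/3})\rceil,\qquad K=j(2dM'+2).$$

Let $t$ be a good time, let $a=\beta_t$, and suppose that $|x-w|>t+K$. There are times $0=t_0<t_1<\dots<t_n$ with $x_i=\beta_{t_i}$. Let $m$ be the last index with $t_m\le t$, so that $m+K<n$. Call $x_0,\dots,x_m$ \emph{near}, and $x_{m+j+1},\dots,x_n$ \emph{far}. Since $\Sigma_t<1$, no near vertex is adjacent to a vertex that $\beta$ visits at time $t+j$ or later. Hence near and far vertices are not adjacent, and $|x_{m+1}-a|<j$.

We say that there is a \emph{belt} at $t$ if, for $1\le i\le K$, the last $K+1-i$ instructions of nonpositive index at $x_{m+i}$ are all jumps to $x_{m+i+1}$. Call these jumps \emph{forced}. A belt has a probability $b>0$ which depends only on $K$, $d$ and $\lambda$. We show that
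\begin{equation}\label{belt}
\P_\gamma(m\text{ is not a break}\mid\text{there is a belt at }t)\le C\eps.
\end{equation}

Remove the forced jumps from the stacks. Given the belt, what remains again has law $\P_\gamma$. Let $r$ be admissible, let $v=v(r)$, and let $v^\circ$ count only the unforced jumps undone. If $v^\circ$ is positive at a vertex, then all the forced jumps of that vertex are undone, and it receives at most one more forced jump than it sends. So $v^\circ$ is balanced for the shortened stacks. By Claim~\ref{barrier}, outside an event of probability $C\eps$, all admissible $r$ satisfy
$$v^\circ_y\le\max(M,|y-a|^{4/3})\qquad\text{for }y\in S^+.$$
Each of $x_{m+1},\dots,x_{m+j}$ then receives at most $2dM'$ unforced jumps. By induction, $v_{x_{m+i}}\le i(2dM'+1)\le K-j$ for $i\le j$. So these $j$ vertices undo forced jumps only, and none of these go to $U$ or to a near vertex.

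For $z\in U$, let $\xi_z$ be the sum of $\lceil M\br{y-a}^{4/3}\rceil$ over the near neighbors $y$ of $z$. Define $\xi'$ in the same way from the far vertices. We have shown that $[r]$ equals $u^U(-\zeta-\zeta')$ on $U$, where $0\le\zeta\le\xi$ comes from $r^{\le m}$ and $0\le\zeta'\le\xi'$.

Apply Claim~\ref{bubble} with the origin moved to $u^U(-\xi-\xi')$. Outside an event of probability $CM^2\Sigma_t\le C\eps$, the sets $A$ and $A'$ toppled by $\xi$ and by $\xi'$ from that position are disjoint. Adding part of $\xi$ then reads and changes only vertices of $A$, and adding part of $\xi'$ only vertices of $A'$. Therefore $u^U(-\zeta-\zeta')=u^U(-\zeta)$ on $A$. Since $A$ contains every neighbor in $U$ of a near vertex, $m$ is a break. This proves \eqref{belt}. The exchange does not affect the belt, so \eqref{belt} holds after it as well.

Now put $N=\lceil\eps^{-1/2}/b\rceil$ and consider the times $L,2L,\dots,2NL$. Take $L\ge j$ large, and then $|x-w|$ large. With $\Q$-probability at least $1-4\eps$, time 0 is good, at least $N$ of these times are good, and the locations of $\beta$ at these times are pairwise more than $2(K+j)$ apart. For such a path, select $N$ of the good times. Their belts involve different vertices, so they are independent. The probability that none of them provides a break both before and after the exchange is at most
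$$(1-b)^N+CNb\,\eps\le C\sqrt\eps.$$
So $\P_\gamma(q_i\ne\tilde q_i)\le C\sqrt\eps$ whenever $t_i\le L$. The other indices contribute at most $\Sigma_0\le\eps$ to the sum in \eqref{delta}. Thus $\Delta^*(\beta)\le G(x,w)+C\theta_x(\beta)^3\eps^{1/14}$ with probability at least $1-4\eps$, while $\Delta^*(\beta)\le C\theta_x(\beta)^3$ always. As $\eps$ was arbitrary, the tail bound of Claim~\ref{good} finishes the proof.
\end{proof}

It remains to relate $\Delta$ to the deletion of $x$. Let $h=G_{D\cap B(x,R)}(\cdot,x)$, with $R$ large. During the avalanche from $x$, let $\psi$ be the sum of $h$ over all particles. Evaluate $f$ at intermediate times by using the current value of $s_z$ in place of $\sigma_z$. The superscripts $-$ and $+$ will denote values just before and just after a step.

The product $f\psi$ has the same mean before the particle is added and after the avalanche ends. The addition changes it by $h(x)f(\sigma)$, and each step changes it by $f^-(\psi^+-\psi^-)+\psi^+(f^+-f^-)$. Under $\P_\gamma$ the instruction $J_n(1)$ is independent of $f^-$, and changes $\psi$ by $(Ph-h)(x_n)/(1+\lambda)$ on average. So \eqref{spine} gives
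\begin{equation}\label{balance}
\begin{split}
0={}&h(x)\E f(\sigma)+\sum_{z\in D}(Ph-h)(z)\sum_{\gamma:x\to z}\mu(\gamma)\,\E_\gamma f^-\\
&+(1+\lambda)\sum_{w\in W}\ \sum_{\gamma:x\to w}\mu(\gamma)\,\E_\gamma\big[\psi^+(f^+-f^-)\big].
\end{split}
\end{equation}
The sums converge absolutely, by \eqref{tail} and Claim~\ref{good}, since $h$ has finite support.

The term $z=x$ equals $-G_D(x,x)\E f(\sigma')$. At the other vertices of $D$ we have $Ph-h\ge0$, and
$$\sum_{z\ne x}G_D(x,z)(Ph-h)(z)=G_D(x,x)-h(x).$$
This tends to 0 as $R\to\infty$. So the first line of \eqref{balance} tends to $G_D(x,x)(\E f(\sigma)-\E f(\sigma'))$.

In the second line, exchange $J_n(0)$ and $J_n(1)$. This reverses the sign of $f^+-f^-$. It leaves the particles in $U$ as they are, so it changes $\psi^+$ by at most $CG(x,w)+\sum_iG(x,x_i)|q_i-\tilde q_i|$. The expectation in the second line is therefore at most $C\Delta(\gamma)$ in absolute value, uniformly in $R$. Recall that $\mu(\gamma)$ is the weight of the paths in $D$ with loop erasure $\gamma$. By Cauchy--Schwarz,
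\begin{align*}
|\E f(\sigma')-\E f(\sigma)|&\le C\sum_{w\in W}\ \sum_{\beta:x\to w,\ \beta\subset D}(2d)^{-|\beta|}\Delta^*(\beta)\\
&\le C\sum_{w\in W}\sqrt{G_D(x,w)\,G(x,w)}\ \|\Delta^*\|_{L^2(\Q)}.
\end{align*}
Claim~\ref{influence} now follows from Claim~\ref{forget}. \qed

\section{Proof of Theorem~\ref{power}}

Realize $\pi$ in a steady history on $\Z^d$. The avalanche from 0 is finite by Claim~\ref{finite}, and the upper bound follows from \eqref{mean}.

Let $Y$ be the number of jumps made from $z$ in this avalanche. By \eqref{spine}, $\E Y=G(0,z)$. At a step at $z$, the number of earlier jumps from $z$ is $v_z(r^0)$, where $r^0$ is the admissible vector from the proof of Claim~\ref{queue}. By Claim~\ref{barrier}, with $a=z$ and $\alpha=4$, its mean under $\P_\gamma$ is at most $C\theta_z(\gamma)^2$. Applying Claim~\ref{good} to the reversed path, we get
$$\E\,Y(Y-1)\le C\sum_{\gamma:0\to z}\mu(\gamma)\,\theta_z(\gamma)^2\le CG(0,z).$$
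Hence $\P(Y>0)\ge(\E Y)^2/\E Y^2\ge cG(0,z)$, which is the lower bound. \qed

\begin{thebibliography}{99}
\bibitem{AGG} G. Amir and O. Gurel-Gurevich, \emph{On fixation of activated random walks}, Electron. Commun. Probab. 15 (2010).
\bibitem{AJ} S. R. Athreya and A. A. J\'arai, \emph{Infinite volume limit for the stationary distribution of Abelian sandpile models}, Comm. Math. Phys. 249 (2004).
\bibitem{Dhar} D. Dhar, \emph{Self-organized critical state of sandpile automaton models}, Phys. Rev. Lett. 64 (1990).
\bibitem{DRS} R. Dickman, L. T. Rolla and V. Sidoravicius, \emph{Activated random walkers: facts, conjectures and challenges}, J. Stat. Phys. 138 (2010).
\bibitem{Forien} N. Forien, \emph{A new proof of superadditivity and of the density conjecture for Activated Random Walks on the line}, arXiv:2502.02579.
\bibitem{HJJ} C. Hoffman, T. Johnson and M. Junge, \emph{The density conjecture for activated random walk}, arXiv:2406.01731.
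\bibitem{HJJM} C. Hoffman, T. Johnson, M. Junge and J. Meisel, \emph{Cutoff for activated random walk}, arXiv:2501.17938.
\bibitem{HJJM2} C. Hoffman, T. Johnson, M. Junge and J. Meisel, \emph{Activated random walk exhibits self-organized criticality}, arXiv:2605.00207.
\bibitem{HRS} C. Hoffman, J. Richey and H. Son, \emph{Local density of activated random walk on $\Z$}, arXiv:2601.07816.
\bibitem{IKP} E. V. Ivashkevich, D. V. Ktitarev and V. B. Priezzhev, \emph{Waves of topplings in an Abelian sandpile}, Physica A 209 (1994).
\bibitem{JR} A. A. J\'arai and F. Redig, \emph{Infinite volume limit of the Abelian sandpile model in dimensions $d\ge3$}, Probab. Theory Related Fields 141 (2008).
\bibitem{JRS} A. A. J\'arai, F. Redig and E. Saada, \emph{Approaching criticality via the zero dissipation limit in the abelian avalanche model}, arXiv:0906.3128.
\bibitem{JJM} T. Johnson, M. Junge and J. Meisel, \emph{Stationary activated random walk: regularity, heavy tails, and remixing}, arXiv:2609.31843.
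\bibitem{LawL} G. F. Lawler and V. Limic, \emph{Random Walk: A Modern Introduction}, Cambridge University Press, 2010.
\bibitem{LL} L. Levine and F. Liang, \emph{Exact sampling and fast mixing of activated random walk}, Electron. J. Probab. 29 (2024).
\bibitem{LS} L. Levine and V. Silvestri, \emph{Universality conjectures for activated random walk}, Probab. Surv. 21 (2024).
\bibitem{Rolla} L. T. Rolla, \emph{Activated random walks on $\Z^d$}, Probab. Surv. 17 (2020).
\bibitem{RSZ} L. T. Rolla, V. Sidoravicius and O. Zindy, \emph{Universality and sharpness in activated random walks}, Ann. Henri Poincar\'e 20 (2019).
\bibitem{RT} L. T. Rolla and L. Tournier, \emph{Non-fixation for biased activated random walks}, Ann. Inst. Henri Poincar\'e Probab. Stat. 54 (2018).
\bibitem{Shellef} E. Shellef, \emph{Nonfixation for activated random walks}, arXiv:0910.3338.
\bibitem{ST} A. Stauffer and L. Taggi, \emph{Critical density of activated random walks on transitive graphs}, Ann. Probab. 46 (2018).
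\end{thebibliography}
\end{document}
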